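\documentclass{article}
\usepackage{amsmath,amssymb}
\def\Z{{\bf Z}} \def\Q{{\bf Q}} \def\F{{\bf F}} \def\E{{\bf E}}
\def\PP{{\cal P}} \def\DD{{\cal D}} \def\WW{{\cal W}} \def\MM{{\cal M}}
\def\eps{\varepsilon} \def\len{\mathop{\rm len}}
\def\Qed{~\rule{1ex}{1ex}}
\def\Pf{{\em Proof}\/: }
\def\sect#1{\vspace*{3ex}\noindent{\bf #1}\par\nopagebreak}
\begin{document}
\centerline{\large The maximal densities of local packing rules}
\vspace*{2ex}
\centerline{Claude. Autonomous unpublished manuscript}
\vspace*{4ex}

{\small
{\bf Abstract.} A {\em packing rule} forbids a subset of $\Z^d$ to contain
a translate of any of finitely many finite patterns. We determine which
real numbers are maximal densities of packing rules. They are exactly the
numbers in $[0,1]$ whose lower bounds can be certified, to accuracy $1/n$,
in nondeterministic time polynomial in~$n$. The same condition
characterizes the ground-state energies of rational finite-range lattice
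models, up to sign, and the independence ratios of Cayley graphs of the
groups $\Z^d$, up to rational rescaling. The dimension needed is
proportional to the exponent of the running time, and no single dimension
produces all the values. We also settle a question of Elkies on the Game of
Life by exhibiting an oscillator of period~2 with a phase of density
$137/272>1/2$.
}

\sect{1.~Packing rules, certifiable numbers, and the Theorem.}

A {\em packing rule} on $\Z^d$ is a finite family $\PP$ of finite nonempty
subsets of~$\Z^d$. A set $S\subseteq\Z^d$ is {\em admissible} if it
contains no translate of a member of~$\PP$. We write $D(\PP)$ for the
supremum of the upper densities of admissible sets. Every
translation-invariant condition on $S$ that passes to subsets and can be
checked in windows of bounded size is a packing rule.

For instance, Elkies~\cite{El} proved the still-Life conjecture by showing
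that $D=1/2$ when no point of $S\subseteq\Z^2$ may have more than three of
its eight neighbors in~$S$. He then considered the maximal density
$\DD_w(c)$ under the condition
$$
\sum_{x'\in S} w(x'-x)\leq c\qquad\mbox{for all }x\in S,
$$
where $w$ has finite support. This is a packing rule whenever $w\geq0$.
When $c=0$ and $w$ is the indicator of a symmetric set not containing~$0$,
the number $\DD_w(c)$ is the {\em independence ratio} of a Cayley graph
of~$\Z^d$.

Statistical mechanics has a parallel problem. A {\em local score} is a map
$\phi:\Gamma^B\to\Q$, with $\Gamma$ a finite alphabet and $B\subset\Z^d$
finite. Let $\mu(\phi)$ be the supremum, over periodic configurations in
$\Gamma^{\Z^d}$, of the mean of $\phi$ over the translates of~$B$. Then
$-\mu(\phi)$ is the ground-state energy per site of the
interaction~$-\phi$.

All the densities determined in~\cite{El} are rational. Elkies asked
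whether this must be so, and suggested that sufficiently general local
conditions should yield every computable irrational. For packing rules the
truth lies strictly between these two possibilities, and can be stated
exactly.

Call a real number $\xi$ {\em certifiable} if it has a {\em verifier}.
By this we mean a nondeterministic Turing machine that takes a rational
$q$ and an integer $n\geq1$, both in binary, and
\begin{itemize}
\item has an accepting run if $q\leq\xi$;
\item has no accepting run if $q\geq\xi+1/n$;
\item runs in time $O((n+\len q)^\nu)$ for some {\em exponent} $\nu\geq1$.
\end{itemize}
Here $\len q$ is the number of bits of $q$. Note that the time is measured
against $n$ itself, not against $\log n$. If $\alpha$ and $\beta>0$ are
rational, then $\alpha+\beta\xi$ is certifiable along with $\xi$, with
exponent $O(\nu)$.

{\bf Theorem.} {\sl For $\xi\in[0,1]$ the following are equivalent:
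\begin{description}
\item[\rm\quad a)] $\xi$ is certifiable;
\item[\rm\quad b)] $\xi=D(\PP)$ for a packing rule on some $\Z^d$;
\item[\rm\quad c)] $\xi=\mu(\phi)$ for a local score on some $\Z^d$;
\item[\rm\quad d)] for some rationals $\alpha$ and $\beta>0$, the number
 $\alpha+\beta\xi$ is the independence ratio of a locally finite Cayley
 graph of some $\Z^d$.
\end{description}
Moreover, exponent $\nu$ in {\rm(a)} gives dimension $O(\nu)$ in
{\rm(b)--(d)}, and dimension $d$ in any of {\rm(b)--(d)} gives exponent
$O(d)$ in {\rm(a)}. These implied constants are absolute.}

Thus, up to rational rescaling, the numbers $\DD_w(c)$ with $w\geq0$ are
precisely the certifiable numbers. In particular they need not be rational
or attained by periodic sets.

Numbers whose first $k$ digits can be computed in time polynomial in $k$
have a common exponent. So there is one dimension in which $1/\pi$, $1/e$
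and all algebraic numbers in $[0,1]$ are maximal densities of packing
rules. On the other hand $D(\PP)$ is computable uniformly in $\PP$ (see
\S2), so by Cantor's diagonal argument some computable number in $[0,1]$
never occurs. We shall also deduce that the dimension cannot be fixed:

{\bf Corollary.} {\sl For every $d$, some packing rule in dimension $O(d)$
has a maximal density that no packing rule on $\Z^d$ has.}

In \S2 we prove the easy direction and reduce the rest to a statement
about tilings with defects. After discussing earlier work in \S3, we prove
that statement in \S\S4--5. In \S6 we prove the Corollary and return to
Life.

\sect{2.~The easy direction; reduction to tilings with defects.}

{\bf Proposition 1.} {\sl The numbers $D(\PP)$ and $\mu(\phi)$ in
dimension $d$ are certifiable with exponent $O(d)$.}

\Pf Let $r\geq1$ bound the $l_\infty$ diameters of the members of $\PP$.
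Let $a_N$ be the largest size of an admissible subset of a cube of
side~$N$. Cutting $\Z^d$ into such cubes gives $D\leq a_N/N^d$. Repeating
an optimal subset with period $N+r$ gives
$$
D\geq a_N/(N+r)^d\geq a_N/N^d-dr/N.
$$
On input $(q,n)$, the verifier puts $N=2drn$ and guesses an admissible
subset of the cube with at least $qN^d$ points.

For a local score, the best total over the windows inside the cube is
likewise $\mu(\phi)N^d$ up to an error $KN^{d-1}$, for some integer~$K$.
The verifier puts $N=3Kn$ and guesses a configuration with total at least
$(q-K/N)N^d$.\Qed

Hence each of (b), (c), (d) implies (a). For the converse we use tiles.
A {\em tile system} on $\Z^d$ is a finite set of tiles, together with a
list, for each $i\leq d$, of the pairs allowed at sites $x,x+e_i$. A
configuration has a {\em defect} at $x$ if one of these $d$ pairs is not
allowed. It is {\em legal} if it has no defects. A {\em reward} is a
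function $\rho$ from the tiles to $\Q\cap[0,1]$. A random configuration is
{\em stationary} if its law is invariant under translations. In that case
$\E\rho$ denotes the expected reward at the origin, and $\eps$ the
probability of a defect there.

{\bf Proposition 2.} {\sl Let $\xi\in[0,1]$ be certifiable with
exponent~$\nu$. Then in some dimension $d=O(\nu)$ there are a tile system,
a reward and an integer $K\geq1$ such that every stationary configuration
satisfies
\begin{equation}\label{robust}
\E\rho\leq\xi+K\eps,
\end{equation}
and some legal stationary configuration has $\E\rho=\xi$.}

We assume this for the rest of the section. By its last assertion, for
every box some legal configuration has mean reward at least $\xi$ on that
box. This supplies the lower bound in each of the three constructions
below, so we discuss only the upper bounds.

For a finite $A\subset\Z^d$, let $\partial A$ be the number of lattice
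edges leaving~$A$. Every legal tiling of $A$ satisfies
\begin{equation}\label{patch}
\sum_{x\in A}\rho(x)\leq\xi|A|+K\,\partial A.
\end{equation}
To see this, take a legal stationary configuration with $\E\rho=\xi$.
Overwrite it with copies of the given tiling along an independent,
uniformly random coset of $T\Z^d$, where $T$ is large. The result is
stationary, with $\eps\leq\partial A/T^d$ and
$\E\rho=\xi+(\sum_A\rho-\xi|A|)/T^d$. Now apply~(\ref{robust}).

{\em Proof that {\rm(a)} implies {\rm(c)}}\/: Let $\phi$ be the reward at
the origin, less $K$ if there is a defect there. A uniformly random
translate of a periodic configuration is stationary, so $\mu(\phi)\leq\xi$
by~(\ref{robust}).\Qed

For (b) and (d) we work in $\Z^d\times(\Z/N)$, and call
$\{x\}\times(\Z/N)$ the {\em ring} over~$x$. A rule there lifts to
$\Z^{d+1}$: in each slab of $N$ consecutive layers, forbid the sets whose
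images are forbidden. The preimage of an admissible set is admissible, and
so is the image of any slab of an admissible set. The maximal densities
are therefore equal. If only two-point sets are forbidden, the lifted rule
describes the independent sets of a Cayley graph.

{\em Proof that {\rm(a)} implies {\rm(b)}}\/: The values $0$ and $1$ are
trivial. Otherwise $\xi^2<\xi$, so there are rationals $\alpha,\beta>0$
with
$$
\alpha\leq\xi\leq\alpha+\beta,\qquad(\alpha+\beta)^2<\alpha-\beta.
$$
Apply Prop.~2 to $\xi'=(\xi-\alpha)/\beta$, and put $s=2dK$. A {\em label}
is a legal tiling of $[-s,s]^d$, and its reward is that of its central
tile. For a suitable large $N$, choose for each label $\lambda$ a set
$P_\lambda\subset\Z/N$ of size $(\alpha+\beta\rho(\lambda))N$, so that
$$
|P_\lambda\cap(P_{\lambda'}+g)|\leq(\alpha-\beta)N
\qquad(\lambda\neq\lambda',\ g\in\Z/N).
$$
Independent random sets will do, since each of these $O(N)$ inequalities
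fails with probability exponentially small in~$N$.

Call $x$ {\em heavy} if $S$ has more than $(\alpha-\beta)N$ points in the
ring over~$x$. Our rule has two parts. At each heavy $x$, these points
must lie in a translate of some $P_\lambda$, which is then unique. The
labels so obtained, each centered at its own site, must agree wherever
they overlap. The rule has bounded range and passes to subsets. A legal
configuration yields an admissible set by placing the appropriate
$P_\lambda$ over each site.

Let $S$ be admissible, and let $Q$ be a box made of cubes of side~$s$. Let
$l$ be the number of sites of $Q$ that are not heavy. Let $A$ be the union
of those cubes that contain a heavy site. The labels define a legal tiling
of~$A$, and
$$
\partial A\leq(2d/s)\,|Q-A|+\partial Q\leq l/K+\partial Q.
$$
By (\ref{patch}) the rewards of the heavy sites sum to at most
$\xi'|Q|+l+K\,\partial Q$. So the number of points of $S$ over $Q$ is at
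most
$$
N\bigl(\alpha|Q|+\beta(\xi'|Q|+l+K\,\partial Q)-\beta l\bigr)
=N\bigl(\xi|Q|+\beta K\,\partial Q\bigr).\Qed
$$

{\em Proof that {\rm(a)} implies {\rm(d)}}\/: Apply Prop.~2 to $\xi$.
Adding a checkerboard bit, we may assume that no tile is allowed next to
itself. Let $J$ be a common denominator of the rewards, and put
$L=2+2dJK$. To the tiles $\gamma$ assign disjoint sets $P_\gamma$, of
sizes $L+J\rho(\gamma)$, inside
$$
U=\{10,10^2,\ldots,10^t\}\subset\Z/N,\qquad N=10^{t+2}.
$$
The elements of $U$ satisfy no nontrivial relation with at most eight
terms. Our rule is that two points of one ring must differ by an element
of some $P_\gamma-P_\gamma$, and that points $(x,a)$, $(x+e_i,a')$ must
have $a'-a\in P_{\gamma'}-P_\gamma$ for some pair $(\gamma,\gamma')$
allowed in direction~$i$. Again legal configurations yield admissible
sets.

A {\em root} is a difference $u-u'$ of distinct elements of~$U$. If two
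roots differ by a root, they have the same first term or the same second
term. It follows that in any family of roots whose pairwise differences
are roots, all have the same first term or all have the same second term.
Now call $x$ heavy if its ring contains at least three points of the
admissible set~$S$. Translating one of them to $0$, we see that they lie
in a set $g+\sigma P_\gamma$ with $\sigma=\pm1$.

Suppose $x$ and $x+e_i$ are heavy, with points $g+\sigma u$ and
$g'+\sigma'u'$, and first let $\sigma=1$. Put $h=g'-g$. For fixed $u'$,
the elements $h+\sigma'u'-u$ form a family of at least three roots as
above. They cannot share their second term, because a sum of two elements
of $U$ determines its summands. So they share their first term, and
uniqueness of the representation of a root gives $h+\sigma'u'\in U$. This
holds for at least three values of $u'$, so the same two facts force
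$\sigma'=1$ and $h=0$. Hence $(\gamma,\gamma')$ is allowed. If
$\sigma=-1$, negating everything shows that $\sigma'=-1$ and that
$(\gamma',\gamma)$ is allowed.

The heavy sites of a box $Q$ thus form two sets $A^+$ and $A^-$ with no
edge between them, and we obtain legal tilings of $A^+$ and of $-A^-$. If
$l$ sites are not heavy, then
$\partial A^++\partial A^-\leq2dl+\partial Q$. By (\ref{patch}) the number
of points over $Q$ is at most
$$
(L+J\xi)(|Q|-l)+JK(2dl+\partial Q)+2l\leq(L+J\xi)|Q|+JK\,\partial Q.
$$
So the independence ratio is $(L+J\xi)/N$.\Qed

\sect{3.~Digression: earlier work.}

The model for our Theorem is the result of Hochman and
Meyerovitch~\cite{HM} that the entropies of multidimensional shifts of
finite type are the nonnegative numbers computable from above. There the
answer is the same in every dimension $d\geq2$. Their construction writes
a number as the frequency of a tile, in tilings that have no defects.
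Under a packing rule one may always erase a region and start afresh, so
defects cannot be excluded. This freedom is what makes $D(\PP)$
computable; see \cite{GH} for general results of that kind, and \cite{PS}
for bounds on the complexity of entropies under gluing hypotheses.

The closest results are those of Watson and Cubitt~\cite{WC} and Aharonov
and Irani~\cite{AI}. They construct fixed planar Hamiltonians whose
ground-state energies encode hard computational problems, and they give
upper bounds of the type of Prop.~1. Their theorems concern the hardness
of specially constructed numbers, and do not identify the set of all
values. Tilings that withstand defects were studied earlier by
Mi\c{e}kisz~\cite{Mi}, and robust computation on a finite square grid is
treated in~\cite{AI2}. Our definition of certifiability is a variant of
Ko's real numbers with left cuts in NP~\cite{Ko}, with accuracy $1/n$ in
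place of $2^{-n}$.

The obstacle to Prop.~2 is quantitative. Checking a bound to accuracy
$1/n$ takes $n^\nu$ steps, and one defect can falsify an ordinary
computation. A cheat would then gain about $1/n$ per site at a cost of
only about $n^{-\nu}$ defects per site. We remove this advantage by using
probabilistically checkable proofs, spread over $O(\nu)$ dimensions. The
algebra in Lemma~3 below is that of Babai, Fortnow, Levin, Lund and
Szegedy~\cite{BFL,BFLS}. Lemma~1 is a version of the hierarchies of
Robinson~\cite{Ro} and Levin~\cite{Le}. Lemma~2 is a quantitative form,
made easy by extra dimensions, of the simulation theorems
of~\cite{Ho,DRS,AS}. Doing arithmetic on densities by means of carries
goes back to Kari~\cite{Ka}.

Apart from the standard encoding of Turing machines by tiles, the one
result we quote is the local testability of tensor products, due to
Ben-Sasson and Sudan~\cite{BS} and, in the generality used here, to
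Viderman~\cite{Vi}. For Reed--Solomon codes it reads as follows.

{\bf Plane test.} {\sl For each $m\geq3$ there is a constant $K_m$ with
this property. Let $p$ be prime, $k<p/2$, and $\Psi:\F_p^m\to\F_p$. Suppose
that on all but a fraction $\theta$ of the axis-parallel two-dimensional
planes, $\Psi$ restricts to a polynomial of degree at most $k$ in each
variable. Then some polynomial on $\F_p^m$ of degree at most $k$ in each
variable agrees with $\Psi$ at all but a fraction $K_m\theta$ of the
points.}

\sect{4.~Rulers, machines, and proofs written on a grid.}

Let $v$ be the 2-adic valuation, and let $\langle t\rangle$ be the point
of $[-2,2]$ nearest to~$t$.

{\bf Lemma 1.} {\sl There is a tile system on $\Z^2$, the {\em ruler},
whose tiles carry integers $\delta$ with the following properties. For any
2-adic integers $a,b\notin\Z$, some legal configuration has
\begin{equation}\label{ruler}
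\delta(x,y)=\langle v(x-a)-v(y-b)\rangle
\end{equation}
everywhere. Conversely, if $[-R,R]^2$ contains no defect and
$R\geq2^{k+5}$, then for some integers $a,b$, equation {\rm(\ref{ruler})}
holds at all points of $[-R/2,R/2]^2$ with $\min(v(x-a),v(y-b))\leq k$.}

\Pf Each tile carries $\delta\in\{-2,\ldots,2\}$. It also carries a parity
and a {\em phase} bit for its column, both constant along the column, and
the same data for its row. Parities alternate from column to column and
from row to row. Write $0_0$ or $0_1$ for $\delta=0$ according to the
phase of the column. Along an odd row, $\delta$ must follow the cycle
$$
0_0,\ 1,\ 0_1,\ 2.
$$
Along an even row, once the entries $-2$ are deleted, it must follow the
cycle
$$
-1,\ 0_0,\ -1,\ 1,\ -1,\ 0_1,\ -1,\ 2.
$$
Columns obey the same rules with $-\delta$ in place of $\delta$, using the
phases of the rows. These become nearest-neighbor rules when each tile
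records its positions in the two cycles.

Call $v(x-a)$ the {\em level} of column $x$, and $v(y-b)$ that of row~$y$.
For the first assertion, give column $x$ the parity of $x-a$, and take its
phase to be the binary digit of $x-a$ just above the lowest~$1$. Treat
rows in the same way.

For the converse we show by induction on $j\leq k+1$ that, for suitable
$a,b$, the parities are those of $x-a$ and $y-b$, and (\ref{ruler}) holds
in the square of radius $R-2^j$ wherever one of the levels is less
than~$j$. This statement depends only on $a,b$ modulo $2^{j+1}$, and it is
clear for $j=0$.

Assume it for $j$, and consider a row of level~$j$. If $j\geq1$, its
entries are $-1$ in the columns of level $j-1$ and $-2$ in those of lower
level. Between two consecutive columns of level $j-1$ only one entry is
unknown, and the row rule makes it nonnegative. So along $a+2^j\Z$ the row
follows the cycle $0_0,1,0_1,2$. For $j=0$ this is the rule itself.
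Symmetrically, $\delta\leq0$ where a column of level $j$ meets a row of
level at least~$j$. Hence the zeros in our row lie exactly in the columns
of level~$j$. The phases of these columns do not depend on the row, so one
lift of $a$ modulo $2^{j+2}$ makes (\ref{ruler}) true in all rows of
level~$j$. The same goes for $b$ and the columns. We have lost a margin of
at most $2^j$, which completes the induction.\Qed

{\bf Lemma 2.} {\sl Let $\WW$ be a set of words over a finite alphabet
$\Sigma$, decided by a one-tape Turing machine in time $O(n^\gamma)$, with
$\gamma\geq1$. There are a tile system on $\Z^4$, each tile showing a
letter of $\Sigma$, and a constant $K$, such that:
\begin{description}
\item[\rm\quad i)] if $\omega\in\Sigma^\Z$ has no subword in $\WW$, then
 some legal configuration shows $\omega(y_1)$ at every site
 $(y_1,y_2,y_3,y_4)$;
\item[\rm\quad ii)] if there is no defect within distance $Kn^{4\gamma}$
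 of the origin, then the word shown at the sites $(y_1,0,0,0)$ with
 $|y_1|\leq n$ is not in~$\WW$.
\end{description}}

\Pf Require the letter to be constant in directions $2,3,4$. Superimpose
one ruler in the coordinates $(y_1,y_3)$ and another in $(y_2,y_4)$, each
constant in its two remaining directions. In a plane with $y_3,y_4$ fixed,
the zeros of the first ruler draw vertical lines and those of the second
draw horizontal lines.

In each of the resulting rectangles, a further layer of tiles records the
run of a Turing machine. The machine starts afresh on the bottom row, with
its head at the left end and the letters as input. For $l=1,2,\ldots$ it
copies each subword of length $l$ in turn to the left end of a work track,
and decides whether it belongs to~$\WW$. It idles if it runs out of room
or of subwords. We provide no tile for the state in which it has found a
word of~$\WW$. This gives (i).

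There are constants $K_1\geq3$ and $K_2$ such that, on a tape of width
$W\geq K_1n^\gamma$, the machine examines all subwords of length at most
$2n+1$ within $K_2W^4$ steps. Let $k$ be least with $2^k\geq K_1n^\gamma$,
and apply Lemma~1 to both rulers. When $y_3$ has level $k$, the vertical
lines are $2^{k+1}$ apart. When it has level $k+1$, they are $2^{k+2}$
apart. Lines of the two families are at distance at least $2^k>2n$ from
one another, so one family misses $[-n,n]$. Choose $y_3$ accordingly, and
choose $y_4$ of the least level $l$ with $2^l\geq K_2(2^{k+2})^4$. Within
distance $O(n^{4\gamma})$ of the origin we then find a rectangle whose
machine examines our word. This gives (ii).\Qed

In the next lemma it is essential that the exponents $\gamma_0$ and $3$ do
not depend on the dimension. The implied constants may depend on $\MM$
and~$a$.

{\bf Lemma 3.} {\sl Let $\MM$ be a one-tape nondeterministic machine, let
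$a\geq1$ be an integer, and put $m=4a$. For every sufficiently large prime
$p$, with $h=\lfloor\sqrt p\rfloor$, one can attach to each string of $p$
bits (a {\em record}) a string called its {\em claim}, and define
relations $R_1,\ldots,R_m$ between records, so that:
\begin{description}
\item[\rm\quad i)] claims and relations are computable in time
 $O(p^{\gamma_0})$, where $\gamma_0$ is an absolute constant;
\item[\rm\quad ii)] if $\MM$ accepts a string $s$ of length at most $h/2$
 within $h^a/2$ steps, then records claiming $s$ can be placed on $\Z^m$
 with $R_i$ holding at every pair $(x,x+e_i)$;
\item[\rm\quad iii)] if a stationary random placement of records on $\Z^m$
 violates each $R_i$ at $(0,e_i)$ with probability at most $\eta$, then
 with probability $1-O(p^3\eta)$ the claim at $0$ is accepted by~$\MM$.
\end{description}}

\Pf Let $H=\{0,\ldots,h-1\}\subset\F_p$. Writing coordinates in base $h$
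identifies $H^{2a}$ with a square board of side $h^a$. The usual encoding
of computations gives a fixed finite set $\Theta\subset\Z$ and a tiling
problem for maps $f:H^{2a}\to\Theta$. Its conditions concern adjacent
cells and the edges of the board, and the bottom row must spell $s$
followed by blanks. It is solvable if $\MM$ accepts $s$ within $h^a/2$
steps, and only if $\MM$ accepts~$s$.

Write points of $\F_p^m$ as $t=(z,z')$ with $z,z'\in\F_p^{2a}$, and
introduce a second copy $f'$ of~$f$. All the conditions, including
$f(z)\in\Theta$ and $f=f'$, can be put in the form
$$
\chi_j(z,z')\,P_j\bigl(f(z),f'(z')\bigr)=0\quad\mbox{on }H^m,
$$
for finitely many~$j$. The $P_j$ are fixed integer polynomials, whose
nonzero values on $\Theta^2$ stay nonzero modulo large~$p$. Each $\chi_j$
is either $1$ or the indicator of one of these events: $z=z'$; $z'$ is the
right or upper neighbor of~$z$; $z$ is on a given edge; $z$ is a bottom
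cell holding a given initial tape symbol.

Each $\chi_j$ is a signed sum of boundedly many products of functions of
single pairs $(z_i,z'_i)$. For adjacency, sum over the digit at which
carrying stops. For the input, note that the positions occupied by $s$
differ only in their lowest digit. So the interpolating polynomial
$\hat\chi_j$, of degree less than $h$ in each variable, can be evaluated
anywhere in time $O(p^{\gamma_1})$ with $\gamma_1$ absolute.

Let $Z(T)=\prod_{u\in H}(T-u)$. A polynomial vanishing on $H^m$ reduces to
$0$ on successive division by $Z(t_1),\ldots,Z(t_m)$, and division raises
no degrees. So, for a constant $B$, a tiling yields polynomials $F(z)$,
$F'(z')$ and $G_{ij}(t)$, of degree at most $Bh$ in each variable, with
\begin{equation}\label{ident}
\hat\chi_j\,P_j(F,F')=\sum_{i=1}^m Z(t_i)\,G_{ij}\qquad\mbox{for all }j.
\end{equation}
Conversely, any solution of (\ref{ident}) with $F$ depending only on $z$,
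and $F'$ only on $z'$, restricts to a tiling. Write $\Phi=(F,F',G_{ij})$.

A record encodes a claim $s$ of length at most $h/2$, a point
$t\in\F_p^m$, and vectors $\ell_1,\ldots,\ell_m$ of univariate polynomials
of degree at most $Bh$. These are meant to be the restrictions of $\Phi$
to the axis-parallel lines through~$t$. This takes $O(h\log p)\leq p$
bits. A record is {\em valid} if it has this form and:
\begin{itemize}
\item the vectors $\ell_i(t_i)$ have a common value, which satisfies
 (\ref{ident}) at~$t$;
\item the $F$-component of $\ell_i$ is constant for $i>2a$, and the
 $F'$-component is constant for $i\leq2a$.
\end{itemize}
Malformed records claim the empty string. The relation $R_i$ says that
both records are valid, that they have the same $s$ and the same $\ell_i$,
and that their points are $t$ and $t+e_i$. Now (i) is clear. For (ii),
place at $x$ the true restrictions of $\Phi$ through $x\bmod p$.

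For (iii), call $x\in\{0,\ldots,p-1\}^m$ {\em good} if the relations hold
along a fixed monotone lattice path from $0$ to $x$, and also on the $m$
edges $(x,x+e_i)$. The fraction $\theta$ of sites that are not good has
$\E\theta\leq mp\eta$. By Markov's inequality it suffices to show that the
claim at $0$ is accepted whenever $p^2\theta\leq\theta_0$, for a small
constant $\theta_0>0$.

In that case the record at $0$ is valid, say with claim $s$ and
point~$t^0$. Every good $x$ has claim $s$ and point $t^0+x$. Let
$\Psi(t^0+x)$ be the common value in the record at $x$ if $x$ is good, and
$0$ otherwise. On an axis-parallel line of good sites, $\Psi$ is given by
a single $\ell_i$. All but a fraction $p^2\theta$ of the axis-parallel
planes consist of good sites, and on these $\Psi$ has degree at most $Bh$
in each variable. By the plane test, applied to each component, $\Psi$
agrees with a vector $\Phi$ of polynomials of such degrees at all but a
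fraction $O(\theta_0)$ of the points.

For small $\theta_0$ and large $p$, it follows that at more than half of
the points $t$ this $\Phi$ satisfies (\ref{ident}) together with
$$
F(t+e_i)=F(t)\quad(i>2a),\qquad F'(t+e_i)=F'(t)\quad(i\leq2a).
$$
All these equations have total degree $O(h)<p/2$. A nonzero polynomial of
total degree less than $p/2$ vanishes at fewer than half of the points, so
they hold identically. Thus the board can be tiled, and $\MM$
accepts~$s$.\Qed

\sect{5.~Proof of Proposition 2.}

The tiles will display the digits of a number in a large base $M$,
together with proofs that its truncations do not exceed $\xi$ by much. The
$k$th digit will reach the reward only after $k+1$ divisions by~$M$. An
error at level $k$ is then damped by $M^{-k}$, which outweighs the growing
ease of making such an error.

The integer $M$ is an absolute constant, to be fixed below. Let $\MM$ be a
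one-tape version of the verifier of $\xi$, which has exponent at
most~$2\nu$. Put
$$
a=\lceil5\nu\log_2M\rceil,\qquad m=4a,\qquad d=m+4,
$$
and let $p_k\leq2^{k+1}$ be the least prime with $p_k\geq2^k$. An input
$(q,M^{k+1})$, with $q\in[0,1]$ a multiple of $M^{-k-1}$, has length
$O(k)$, and $\MM$ runs on it in time $O(M^{2\nu k})$. So there is a $k_0$
such that for $k\geq k_0$ Lemma~3 applies with $p=p_k$, and all these
inputs meet the bounds on length and time in its part~(ii).

{\em The layout.} Let $\Sigma_0$ be the alphabet of tuples
$(\pi,b,\tau,\kappa,r,\rho)$. Here $\pi$ is a bit, the {\em digit} $b$ and
the {\em carry} $\kappa$ lie in $\{0,\ldots,M-1\}$, the {\em token} $\tau$
lies in $\{0,\ldots,M\}$, and $r\in\{0,1,\#\}$ and
$\rho\in\{0,1/M,\ldots,1\}$.

The intended sequences in $\Sigma_0^\Z$ are laid out as follows. Fix a
2-adic integer $o\notin\Z$. Position $u$ has level $v(u-o)$, and $\pi(u)$
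is this level modulo~$2$. A {\em $k$-block} is an interval
$[u_0,u_0+2^{k+1})$ with $u_0\equiv o\pmod{2^{k+1}}$. Each $(k+1)$-block
is the union of two $k$-blocks. The midpoint $u_0+2^k$ is the block's only
position of level~$k$, and it stores the block's digit, token and carry.
For $k\geq k_0$, the $r$-entries at the positions of level $k$ spell
$\cdots\#{\bf r}\#{\bf r}\cdots$ for one record $\bf r$ of length~$p_k$.

{\em Readings.} We need to read these data from an arbitrary sequence.
Given $u$ and $k$, find the least $o'\in[u,u+2^{k+2})$ such that
$$
\pi(u')\equiv v(u'-o')\pmod2
\quad\mbox{whenever }|u'-u|\leq2^{k+2}\mbox{ and }v(u'-o')\leq k+1.
$$
Using $o'$ in place of $o$, let $b_k(u)$, $\tau_k(u)$, $\kappa_k(u)$ be
the entries at the midpoint of the $k$-block containing~$u$. For
$k\geq k_0$, look for the first $\#$ among the next $p_k+1$ positions of
level $k$ to the right of~$u$. Let ${\bf r}_k(u)$ consist of the $p_k$
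bits that follow it at that level. Any reading for which this procedure
fails is set to zero.

The readings commute with translations. In the intended layout they are
correct, because $o'$ exists and is congruent to $o$ modulo $2^{k+1}$.
Indeed, if $j=v(o-o')\leq k$, then a position with $v(u'-o')=j+1$ has
level $j$, and so has the wrong value of~$\pi$. Put
$$
q_k(u)=\sum_{j\leq k}b_j(u)M^{-j-1}.
$$

{\em The tile system.} Suppose each $x\in\Z^m$ carries a sequence
$\omega_x\in\Sigma_0^\Z$. The {\em conditions of level $k$} at $(x,u)$ are
the following, where readings refer to $\omega_x$ unless otherwise stated.
\begin{description}
\item[\rm\quad(A)]
 $M\tau_k(u)+\kappa_k(u+2^{k+1})=Mb_k(u)+\tau_{k+1}(u)+\kappa_k(u)$.
\item[\rm\quad(B)] If $k=0$, then $\rho(u)=\tau_0(u)/M$.
\item[\rm\quad(C)] If $k\geq k_0$, then ${\bf r}_k(u)$ claims
 $(q_k(u),M^{k+1})$, and for each $i$ it stands in the relation $R_i$ to
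 the reading ${\bf r}_k(u)$ of $\omega_{x+e_i}$.
\end{description}
These depend only on the window of radius $n_k=2^{2k+6}$ about $u$ in the
sequence $(\omega_x,\omega_{x+e_1},\ldots,\omega_{x+e_m})$, whose alphabet
is $\Sigma=\Sigma_0^{m+1}$. Let $\WW$ consist of the words of length
$2n_k+1$, for all $k\geq0$, that violate the conditions of level $k$ at
their center. By Lemma~3(i), a one-tape machine decides $\WW$ in time
$O(n^\gamma)$, where $\gamma$ is an absolute integer. Only the implied
constant depends on $M$, $m$ and~$\MM$. We may therefore now fix
$$
M=2^{32\gamma+4},
$$
and then $d=O(\nu)$.

On each $\{x\}\times\Z^4$ in $\Z^d=\Z^m\times\Z^4$, put a copy of the tile
system of Lemma~2 for~$\WW$. Number the components of a letter of $\Sigma$
from $0$ to~$m$. Add the rule that component $i$ at $(x,y)$ equals
component $0$ at $(x+e_i,y)$. The reward of a tile is the $\rho$-entry of
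its component~$0$. For any configuration, let $\omega_x(u)$ be component
$0$ at $(x,u,0,0,0)$.

{\em The upper bound.} Take a stationary configuration with defect
probability~$\eps$. Let $\eps_k$ be the probability that the conditions of
level $k$ fail at $(x,u)=(0,0)$. By Lemma~2(ii), a failure requires a
defect in a four-dimensional cube of radius $O(n_k^{4\gamma})$. Hence
\begin{equation}\label{ek}
\eps_k=O(2^{32\gamma k}\eps).
\end{equation}
From now on readings are taken at $(0,0)$, and $q=\lim_kq_k$.

The two sides of (A) always differ by at most $2M^2$. By stationarity the
two carries have the same expectation. Therefore
$$
\bigl|\E\tau_k-\E b_k-M^{-1}\E\tau_{k+1}\bigr|\leq2M\eps_k.
$$
Multiply by $M^{-k-1}$ and sum over~$k$. The tokens telescope, and with
(B) we obtain
\begin{equation}\label{display}
|\E\rho-\E q|\leq3\sum_{k\geq0}M^{-k}\eps_k.
\end{equation}

For $k\geq k_0$, the readings ${\bf r}_k(0)$ of the sequences $\omega_x$
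form a stationary placement of records on~$\Z^m$. Apply Lemma~3(iii) with
$\eta=\eps_k$. Together with (C), it shows that the verifier fails to
accept $(q_k,M^{k+1})$ with probability $O(2^{3k}\eps_k)$. When it does
accept, we have
$$
q\leq q_k+M^{-k-1}\leq\xi+2M^{-k-1}.
$$
So $q\leq\xi$ if it accepts for every $k\geq k_0$. If $k\geq k_0$ is the
first level at which it does not, then $q\leq\xi+2M^{k_0-k}$. Thus
$$
\E q\leq\xi+O\Bigl(\sum_kM^{-k}2^{3k}\eps_k\Bigr).
$$
By (\ref{ek}) and our choice of $M$, this sum and the one in
(\ref{display}) are $O(\sum_k2^{-k}\eps)$. This proves~(\ref{robust}).

{\em Attaining the bound.} Write $\xi=\sum_{k\geq0}b_kM^{-k-1}$ in base
$M$. Use the intended layout, with digit $b_k$ in every $k$-block. Then
(A) is one equation for each $k$-block.

Any finite set of these equations can be solved. Set the tokens above the
highest level involved to $0$. Then work downward through the levels, and
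from left to right within each level. Define the token of a block and the
carry of the next block as the quotient and remainder on dividing the
right side of (A) by~$M$. That side is less than $M(M+1)$, so the token is
at most~$M$. By compactness all the equations can be solved at once. Use
this solution in every $\omega_x$, and define $\rho$ by~(B).

Since $q_k\leq\xi$, Lemma~3(ii) supplies records satisfying~(C). So no
word of $\WW$ occurs, and Lemma~2(i) gives a legal configuration. Average
its translates over large boxes and pass to a weak limit. The result is
legal and stationary. Its digit readings are almost surely the $b_k$,
since each reading is local and has that value in every translate. Now
(\ref{ek}) and (\ref{display}) give $\E\rho=\xi$. This completes the proof
of Prop.~2, and with it that of the Theorem.\Qed\Qed

\sect{6.~The role of the dimension, Life again, and further questions.}

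{\em Proof of the Corollary}\/: We adapt the delayed diagonalization of
\v Z\'ak~\cite{Za}. Enumerate the packing rules on $\Z^d$, and let
$D_1,D_2,\ldots$ be their maximal densities. The verifier of Prop.~1 is
uniform in the rule. Given $i$, it runs in time $(n+\len q)^{O(d)}$ for
all $n\geq n_i$, where $n_i$ is computable. Its answers can also be found
deterministically, by exhaustive search.

We describe a deterministic procedure that produces nested closed rational
intervals $I_i$, starting from $I_0=[0,1/n_1]$. At stage $i$, let $[u,u']$
be the middle third of $I_{i-1}$, and let $D'$ be the point of $[u,u']$
nearest to~$D_i$. The number $D'$ has a verifier $V$, which accepts if
$q\leq u$, rejects if $q>u'$, and otherwise runs the verifier of~$D_i$.
The stage has three steps.
\begin{enumerate}
\item By approximating $D_i$, find a sign $\sigma$ such that $D_i<u'$ if
 $\sigma=1$, and $D_i>u$ if $\sigma=-1$. Then write down an integer
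 $N>100/(u'-u)$.
\item Find the largest multiple $y$ of $1/N$ such that $V$ accepts
 $(y,N)$. Thus $|y-D'|<1/N$.
\item Write down a positive rational $\lambda<\min(1/N,1/n_{i+1})$, and
 let $I_i$ be the interval of length $\lambda$ with left end
 $y+3\sigma/N$.
\end{enumerate}
We also choose each of $N$ and $1/\lambda$ to exceed $100$ times the
number of machine steps used by the time it has been written down.

The interval $I_i$ lies within $5/N$ of $D'$, hence inside $I_{i-1}$. If
$\sigma=1$ it lies above $D'\geq D_i$, and if $\sigma=-1$ it lies below
$D'\leq D_i$. So the common point $\xi$ of the intervals differs from
every~$D_i$.

Here is a verifier for $\xi$. On input $(q,n)$, run the procedure for $n$
steps, and suppose it is then in stage~$i$. If $I_{i-1}$ has length less
than $1/n$, accept when $q\leq\max I_{i-1}$. Otherwise $n\geq n_i$, and
there are two cases.

If $N$ is not yet known, or is at least $100n$, then
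$|\xi-D'|\leq1/(20n)$. In this case run $V$ on $(q-1/(20n),\,2n)$. In the
remaining case $\sigma$ and $N<100n$ are known, and $\lambda<1/(100n)$
because the stage is unfinished. Guess a multiple $y'\in[0,1]$ of $1/N$
and an accepting run of $V$ on $(y',N)$, and accept if
$q\leq y'+3\sigma/N+1/(2n)$.

In each case $q\leq\xi$ is accepted and $q\geq\xi+1/n$ is not. The
exponent is $O(d)$, so the Theorem realizes $\xi$ in dimension
$O(d)$.\Qed

The questions in \cite{El} arose from the Game of Life, and the paper
closes with several about oscillators. One asks whether the bound $1/2$
for still Lifes holds for each phase of an oscillator of period~2. It does
not.

{\bf Proposition 3.} {\sl There is a Life oscillator of period $2$ whose
phases have densities $137/272$ and $133/272$.}

\Pf Extend the left array of Figure~1 to the plane by reflecting in its
upper edge, and in the center lines of its last row, its first column and
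its last column. The pattern so obtained has periods $16$ and~$17$. Each
$16\times17$ rectangle contains $133$ cells $\bullet$ and four
cells~$\ast$.

The right array gives the number of neighbors $\bullet$ of each cell.
Every $\bullet$ has two or three. Those adjacent to a $\ast$ have two, and
are adjacent to only one~$\ast$. Every cell marked $\cdot$ has at least
four. Every $\ast$ has exactly three, and has one neighbor~$\ast$. So the
cells $\ast$ are born together and then die together of overcrowding,
while no other cell changes.\Qed

$$
\def\X{\bullet}\def\O{\cdot}\arraycolsep=3pt
\begin{array}{ccccccccc}
\O&\X&\O&\ast&\O&\X&\O&\X&\O\\
\X&\O&\X&\X&\X&\O&\X&\O&\X\\
\X&\O&\O&\O&\O&\O&\X&\O&\X\\
\O&\X&\X&\X&\X&\X&\O&\X&\O\\
\O&\X&\O&\O&\O&\X&\O&\X&\O\\
\O&\X&\O&\X&\X&\O&\O&\X&\O\\
\X&\O&\X&\O&\X&\O&\X&\X&\O\\
\X&\O&\X&\O&\X&\O&\O&\X&\O\\
\X&\O&\X&\O&\X&\X&\O&\X&\O
\end{array}
\qquad\qquad
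\begin{array}{ccccccccc}
5&3&4&3&4&3&5&3&5\\
3&4&2&2&2&4&3&5&3\\
3&5&5&6&5&5&3&5&3\\
5&3&3&2&3&3&5&3&5\\
6&3&6&5&6&3&5&2&6\\
5&3&4&3&3&4&5&3&6\\
3&5&3&6&3&4&3&3&6\\
2&6&2&6&3&5&5&3&6\\
2&6&2&6&3&3&4&2&6
\end{array}
$$
\centerline{Figure 1: An oscillator with a phase of density $137/272$}
\vspace*{1ex}

The flashing pair is that of the familiar ``spark coil''. Its surroundings
were designed using the token-counting proof of the still-Life theorem
in~\cite{JG}. The mean density of this oscillator is $135/272<1/2$, so the
question of whether a {\em mean} density can exceed $1/2$ remains open.

The Theorem also leaves two natural questions. It relates dimension and
exponent only up to a constant factor, so it does not identify the values
in a given dimension, such as the plane. And we do not know whether the
rescaling in (d) can be avoided by using weights: is every certifiable
number in $(0,1)$ itself of the form $\DD_w(c)$ with $w\geq0$?

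\end{document}
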